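\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQb}{\overline{\mathbb{Q}}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
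\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Universal Deformations of Blow-Ups]{Every Smooth Projective Family in Dimension at Least Three Becomes Universal after Blowing Up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth projective family of relative dimension at least three over a scheme of finite type over $\ZZ$ can be blown up, \'etale locally on the base, to the universal deformation of its special fibre. This yields Murphy's law without smooth parameters in every birational class over $\QQb$ of dimension at least three, and in particular rigid manifolds of Kodaira dimension zero that are not infinitesimally rigid.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A compact complex manifold $X$ is \emph{rigid} if all its small deformations are isomorphic to $X$, and \emph{infinitesimally rigid} if $H^1(X,\Theta_X)=0$. The two notions differ when the Kuranishi space of $X$ is a non-reduced point. Non-reduced Kuranishi spaces have been known since the early 1960s, when Mumford \cite{Mum62} used a stability theorem of Kodaira \cite{Kod63} to produce one by blowing up a curve in $\PP^3$. In 1971, Morrow and Kodaira asked for a rigid manifold that is not infinitesimally rigid \cite{MK71}.

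In 2006, Vakil showed that every singularity of finite type over $\ZZ$ appears in the deformation space of a smooth projective variety, up to a smooth factor \cite{Vak06}. Because of this factor, his ``Murphy's law'' does not produce rigid varieties. The problem of Morrow and Kodaira was solved by Bauer and Pignatelli \cite{BP21} with surfaces of general type, and an example with ample canonical class followed in \cite{BBP22}. Products give examples of higher dimension, but never of Kodaira dimension $0$ or $1$, although infinitesimally rigid manifolds with these Kodaira dimensions exist (cf. \cite{BC18}, \cite{BG20}). In Kodaira dimension zero there is a further difficulty: K\"ahler manifolds with torsion canonical class are unobstructed, so a smooth minimal model cannot be an example.

This leads to the question of what the birational class of a variety tells us about its deformations. Which singularities occur in the deformation spaces of the smooth models of a given variety? More generally, which families are birational to a universal deformation? For surfaces, blowing up does not change the singularity type. In higher dimensions, Liedtke and Satriano showed that liftability to characteristic zero is not a birational invariant \cite{LS14}, and Achinger and Zdanowicz constructed non-liftable blow-ups of $\PP^3$ \cite{AZ17}.

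Our main result says that from dimension three on, there is no restriction at all:

\begin{theorem}\label{theo:main}
Let $S$ be a scheme of finite type over $\ZZ$, let $s$ be a geometric point of $S$, and let $\sZ\to S$ be a smooth projective morphism whose geometric fibres are connected of dimension $n\geq 3$. After replacing $S$ by an \'etale neighbourhood of $s$, there is a finite sequence of blow-ups
\[
\sX\longrightarrow\cdots\longrightarrow\sZ
\]
with centres smooth over $S$, such that $\sX\to S$ is the universal deformation of its fibre over $s$.
\end{theorem}

The base may be singular or non-reduced, and no hypothesis is made on the Kodaira--Spencer map of $\sZ$. For constant families over the complex numbers, we obtain the following.

\begin{theorem}\label{theo:complex}
Let $n\geq 3$.
\begin{enumerate}
\item Let $Z$ be a projective manifold of dimension $n$ and $(S,s)$ a pointed scheme of finite type, both defined over $\QQb$. Then some iterated blow-up of $Z$ with smooth centres has Kuranishi space isomorphic to the analytic germ $(S,s)$.
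\item Let $A$ be a finite-dimensional local $\CC$-algebra. A birational class of projective $n$-folds contains a projective manifold with Kuranishi space $\Spec A$ if and only if both the class and $A$ are defined over $\QQb$.
\item For every $\kappa\in\{-\infty,0,\ldots,n\}$, there is a simply connected projective manifold of dimension $n$ and Kodaira dimension $\kappa$ that is rigid but not infinitesimally rigid.
\end{enumerate}
\end{theorem}

In positive characteristic, Theorem~\ref{theo:main} allows us to prescribe how far a birational model lifts.

\begin{theorem}\label{theo:charp}
Let $Z$ be a smooth projective variety of dimension at least $3$ over an algebraically closed field $k$ of characteristic $p>0$.
\begin{enumerate}
\item Some iterated blow-up of $Z$ with smooth centres does not lift to any local Artin ring with residue field $k$ in which $p\neq0$.
\item If $k=\overline{\FF}_p$ and $Z$ has a projective lift to the Witt vectors $W_m(k)$ of length $m\geq 1$, then some such blow-up has universal deformation ring $W_m(k)$.
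\end{enumerate}
\end{theorem}

Two ingredients of the proof are classical. Deformations of a blow-up correspond to deformations of the variety together with the centre (\cite{Kod63}, \cite{Hor76}); this principle underlies \cite{Mum62}, \cite{LS14} and \cite{AZ17}. Polynomial equations can be encoded by incidences of points and lines. This idea of von Staudt and Mn\"ev \cite{Mne88} is used scheme-theoretically in \cite{KM98} and \cite{Vak06}, and by Paranjape \cite{Par02} to characterize surfaces over $\QQb$ by means of rigid plane curves.

We place such an incidence configuration on a surface $C\times\PP^1$ inside the exceptional divisor over a complete intersection curve $C$. The configuration imposes the equations of $S$, and it also records enough values of two functions on $C$ to determine this curve. The curve in turn determines the ambient variety to first order. The general position needed for the configuration is achieved with roots of unity. As these do not deform, no smooth parameters appear.

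\bigskip
The paper has the following structure. Section~\ref{sec:prelim} recalls the deformation theory of blow-ups. In Section~\ref{sec:plane}, we encode the base in a configuration of points and lines in the affine plane. Section~\ref{sec:construction} transfers this configuration to the family and defines $\sX$. The deformations of its special fibre are determined in Section~\ref{sec:deformations}, and the three theorems are deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Let $S$ be a scheme of finite type over $\ZZ$ and $s\colon\Spec k\to S$ a point with $k$ algebraically closed.

\begin{notation}
We put $W:=k$ in characteristic zero and $W:=W(k)$ otherwise. By an \emph{Artin ring} we mean a local Artin $W$-algebra with residue field $k$, and homomorphisms are local $W$-algebra homomorphisms. Let $R$ be the completed local ring of $S\times_{\ZZ}\Spec W$ at $s$. Then
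\[
h_R(A):=\Hom(R,A)
\]
is the set of lifts $\Spec A\to S$ of $s$. The ring $R$ does not change if we pass to an \'etale neighbourhood of $s$.

We denote by $O$ the strict henselization of $S$ at $s$. It maps naturally to $R$. The image of $r\in O$ in $k$ is written $\bar r$ and called the \emph{residue} of $r$. Roots of unity in $k$ lift uniquely to roots of unity of the same order in $O$ and in every Artin ring, and we identify them with these lifts.
\end{notation}

For a smooth projective variety $X$ over $k$, let $\Def_X(A)$ be the set of isomorphism classes of deformations of $X$ over the Artin ring $A$. This functor has a hull \cite{Sch68}. If $k=\CC$, the hull is the completed local ring of the Kuranishi space.

\begin{definition}
A smooth projective family $\sX\to S$ is the \emph{universal deformation} of its fibre $X$ over $s$ if the induced map $h_R\to\Def_X$ is an isomorphism of functors.
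\end{definition}

\begin{remark}\label{rem:basic}
We use the following standard facts about proper flat schemes over an Artin ring $A$. They follow from Nakayama's lemma or by induction on the length of $A$.
\begin{enumerate}
\item A morphism is a closed immersion, an isomorphism or smooth if its special fibre is.
\item A line bundle has no non-zero sections if its special fibre has none.
\item If the special fibre is reduced and connected, then every global function lies in $A$.
\end{enumerate}
\end{remark}

The next lemma is well known (cf. \cite{Hor76}, \cite{LS14}, \cite{AZ17}). We recall the argument.

\begin{lemma}\label{le:blowup}
Let $M$ be a smooth projective variety over $k$ and $\pi\colon M'\to M$ the blow-up of a smooth closed subscheme $Y$ of codimension at least $2$. Every deformation $M'_A$ of $M'$ is the blow-up of a deformation $M_A$ of $M$ along a deformation $Y_A\subset M_A$ of $Y$. The pair $(M_A,Y_A)$ is canonically determined by $M'_A$, compatibly with base change.
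\end{lemma}

\begin{proof}
Let $E$ be the exceptional divisor and $N$ the normal bundle of $Y$. There is an exact sequence (cf. \cite[Lemma~15.4]{Ful98})
\[
0\longrightarrow\Theta_{M'}\longrightarrow\pi^*\Theta_M\longrightarrow(\pi|_E)^*N/\sO_E(E)\longrightarrow0.
\]
Since $R\pi_*\sO_E(E)=0$, we obtain $R\pi_*\Theta_{M'}=\ker(\Theta_M\to N)$. The groups $H^1$ and $H^2$ of this kernel are the tangent space and an obstruction space for deformations of the pair $(M,Y)$ (cf. \cite[Section~3.4]{Ser06}). Thus, blowing up defines a map of deformation functors that is bijective on tangent and obstruction spaces. Such a map is smooth, hence surjective.

The exceptional divisor $E_A$ is the only deformation of $E$ in $M'_A$ because $H^0(\sO_E(E))=0$. The pair is recovered from the sheaves $\pi_*\sO_{M'_A}\supset\pi_*\sO_{M'_A}(-E_A)$.
\end{proof}

\section{Configurations of Points and Lines}\label{sec:plane}

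In this section, we describe the functor $h_R$ by collinearity conditions in the affine plane. Blowing up a point forces all later centres through it to keep passing through it. Therefore, every incidence in the special fibre of our configuration has to hold over $O$ as well.

We fix a finite subset $\Xi\subset O$ whose residues are pairwise distinct and different from $0$ and $1$. The first step is to simplify the equations of $S$.

\begin{lemma}\label{le:presentation}
There is a finite set $\Omega$ with $\Xi\subset\Omega\subset O$, all of whose residues are different from $0$ and $1$, with the following property. Let $A$ be an Artin ring and $r\mapsto a_r$ a map $\Omega\to A$ such that $a_r$ has residue $\bar r$ and
\[
rr'=r''\ \Longrightarrow\ a_ra_{r'}=a_{r''},\qquad\qquad r+r'=1\ \Longrightarrow\ a_r+a_{r'}=1
\]
for all $r,r',r''\in\Omega$. Then this map is induced by a unique homomorphism $R\to A$.
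\end{lemma}

\begin{proof}
Choose an affine \'etale neighbourhood $\Spec O'$ of $s$ on which the elements of $\Xi$ are defined, and ring generators $z_1,\ldots,z_h$ of $O'$ that include them. Replacing $z_j$ by $1+z_j$ where necessary, we may assume that all $\bar z_j$ are non-zero. Write each of finitely many defining relations of $O'$ as an equality between two sums of monomials in the $z_j$. Repetitions, the monomial $1$ and empty sums are allowed. Let $\sM$ be a finite set of monomials that is closed under taking divisors and contains $1$, the $z_j$ and all monomials in these relations.

Let $\theta$ be a root of unity of large prime order $N$, and let $\Omega_0$ consist of $\Xi$ and the elements
\[
\theta^j\quad(0<j<N),\qquad\theta m,\ \theta^2m\quad(m\in\sM),\qquad\theta^2+\theta\sigma,
\]
where $\sigma$ runs through the partial sums of both sides of the relations. For large $N$, none of them has residue $0$ or $1$. Consecutive partial sums $\sigma$ and $\sigma+m$ give an identity $x+y=z$ in $\Omega_0$, with $x=\theta^2+\theta\sigma$ and $y=\theta m$. We obtain $\Omega$ by adding $x/z$ and $y/z$ for each such identity. These two elements have non-zero residues and sum $1$, so their residues are different from $1$.

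Now let $(a_r)$ be given. We have $a_{\theta^j}=a_\theta^j$ for $0<j<N$, and $\theta^{N-1}\theta^2=\theta$ yields $a_\theta^N=1$. Hence, $a_\theta=\theta$. Put $b_m:=a_{\theta m}/\theta$ for $m\in\sM$. The identities
\[
(\theta m)(\theta m')=\theta^2mm'=\theta\cdot(\theta mm')
\]
show that $b_mb_{m'}=b_{mm'}$ whenever $mm'\in\sM$. For $x+y=z$ as above, we get
\[
a_x+a_y=(a_{x/z}+a_{y/z})\,a_z=a_z.
\]
By induction, $a_{\theta^2+\theta\sigma}=\theta^2+\theta\,\sigma(b_{z_1},\ldots,b_{z_h})$ for all partial sums $\sigma$. The two sides of a relation define the same element of $\Omega$, so the $b_{z_j}$ satisfy the relations of $O'$. They define a lift of $s$, that is, a homomorphism $R\to A$. The identities above, together with $a_\theta a_r=a_{\theta r}$ for $r\in\Xi$, show that it maps every $r\in\Omega$ to $a_r$. It is unique because $\theta z_j\in\Omega$ for all $j$.
\end{proof}

Different elements of $\Omega$ may have the same residue. We will separate them by multiplying with roots of unity, which requires the following finiteness statement. Its proof is the Galois argument of Boxall \cite{Box92}. For a prime $\ell$ invertible in $k$, let $\mu_{\ell^\infty}\subset k^*$ be the group of roots of unity of $\ell$-power order.

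\begin{lemma}\label{le:torsion}
Let $\Phi\subset\mathbb A^2_k$ be an irreducible curve that meets both $k^*\times\{0\}$ and $\{0\}\times k^*$. Then $\Phi\cap(\mu_{\ell^\infty})^2$ is finite for every sufficiently large prime $\ell$.
\end{lemma}

\begin{proof}
The stabilizer of $\Phi$ in $(k^*)^2$ permutes the finitely many points of $\Phi$ on each punctured axis, so it is finite. Let $\ell$ be odd, invertible in $k$ and larger than the order of this stabilizer. Choose a finitely generated field of definition $K\subset k$ of $\Phi$ that contains $\mu_\ell$. Since $K$ contains only finitely many roots of unity, it suffices to consider the points $P\in\Phi\cap(\mu_{\ell^\infty})^2$ that are not $K$-rational.

The coordinates of such a point generate a group $\mu_{\ell^j}$, and the Galois group of $K(P)/K$ is a non-trivial $\ell$-subgroup of $(\ZZ/\ell^j)^*$. An element of order $\ell$ in it is congruent to $1$ modulo $\ell^{j-1}$. Thus, it maps $P$ to $\omega P$ for some non-trivial $\omega\in(\mu_\ell)^2$. Hence, $P$ lies in one of the finite sets $\Phi\cap\omega^{-1}\Phi$.
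\end{proof}

By a \emph{line}, we mean the graph of a function $L(x)=\lambda x+\lambda'$ with $\lambda\in O^*$ and $\lambda'\in O$.

\begin{prop}\label{prop:plane}
Let $\Delta\subset k$ be a finite set and $\Phi$ a curve as in Lemma~\ref{le:torsion}. Assume that $\bar c\notin\Delta$ and $(\bar c,\bar c)\notin\Phi$ for all $c\in\Xi\cup\{0,1\}$. Then there are a finite set $\Lambda\subset O$ containing $\Xi\cup\{0,1\}$, a set $\sP\subset\Lambda^2$ containing all points $(\lambda,\lambda)$, and a finite set $\sL$ of lines containing $y=x$, such that:
\begin{enumerate}
\item The residues of the elements of $\Lambda$ are pairwise distinct and lie outside $\Delta$. No point of $\sP$ has its residue on $\Phi$.
\item Every $L\in\sL$ contains at least two points of $\sP$. If $(x,y)\in\sP\cup\Xi^2$ and $y-L(x)$ has residue $0$, then $y=L(x)$.
\item Let $A$ be an Artin ring and $\lambda\mapsto[\lambda]$ a map $\Lambda\to A$ that preserves residues, with $[0]=0$ and $[1]=1$. Assume that for each $L\in\sL$, there is an affine function $L_A$ over $A$ with $[y]=L_A([x])$ for all $(x,y)\in\sP$ on $L$. Then the map is induced by a unique homomorphism $R\to A$.
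\end{enumerate}
\end{prop}

\begin{proof}
Take $\Omega$ as in Lemma~\ref{le:presentation}. Fix a prime $\ell$ so large that Lemma~\ref{le:torsion} applies to $\Phi$ and to the curve $x+y=1$, and that $\mu:=\mu_{\ell^\infty}$ contains no residue of an element of $\Omega$, no element of $\Delta$, and no $c$ with $(c,c)\in\Phi$. This is possible since the elements to be avoided are finite in number and different from $1$.

We introduce a variable $t_r$ for each $r\in\Omega$, two variables $\alpha_\rho,\beta_\rho$ for each identity $\rho\colon rr'=r''$ in $\Omega$, and one more variable $\zeta$. They will receive values in $\mu$ such that $G:=\langle\zeta\rangle$ contains all the other values. Put
\[
\Lambda:=\{0\}\cup G\cup\Xi\cup\{t_rr\mid r\in\Omega\}\cup\{\alpha_\rho r,\ \beta_\rho r',\ \alpha_\rho\beta_\rho r''\mid\rho\colon rr'=r''\}.
\]
We call the points
\[
(c,\,t_cc)\quad(c\in\Xi),\qquad(t_rr,\,\alpha_\rho r),\quad(t_{r'}r',\,\beta_\rho r'),\quad(t_{r''}r'',\,\alpha_\rho\beta_\rho r'')\quad(\rho\colon rr'=r'')
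\]
\emph{links}. Each of them has the form $(mr,m'r)$ with monomials $m,m'$ in the variables. The sets $\sL$ and $\sP$ consist of the lines and points in Table~\ref{tab:lines}.

\begin{table}[h]
{\footnotesize\def\arraystretch{1.5}
\begin{tabular}{|c|l|l|l|}\hline
type & index & line & points\\ \hline\hline
I & & $y=x$ & $(\lambda,\lambda)$ for $\lambda\in\Lambda$\\ \hline
II & & $y=\zeta x$ & $(0,0)$, and $(g,\zeta g)$ for $g\in G$\\ \hline
III & link $(mr,m'r)$ & $y=(m'/m)\,x$ & $(0,0),\ (1,m'/m),\ (mr,m'r)$\\ \hline
IV & $\rho\colon rr'=r''$ in $\Omega$ & $y=\alpha_\rho r\,x$ & $(0,0),\ (1,\alpha_\rho r),\ (\beta_\rho r',\alpha_\rho\beta_\rho r'')$\\ \hline
V & $r+r'=1$ in $\Omega$ & $x/t_r+y/t_{r'}=1$ & $(t_r,0),\ (0,t_{r'}),\ (t_rr,t_{r'}r')$\\ \hline
\end{tabular}}
\medskip
\caption{The plane configuration.}\label{tab:lines}
\end{table}

We claim that (1) and (2) hold as soon as finitely many non-zero Laurent polynomials over $k$ do not vanish at the chosen values. We then call the values general. Since $\mu$ is infinite, general values exist, and we can choose $\zeta$ last and of larger order than all the others.

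Apart from $0$ and the elements of $G$, every element of $\Lambda$ is a monomial times an element of $\Omega$. Its residue therefore lies outside $\mu\cup\{0\}$. These monomials are pairwise different, except that all elements of $\Xi$ have the monomial $1$. This gives the first part of (1).

Next, we consider the points of $\sP\cup\Xi^2$. Besides the origin, there are three kinds: the points $(g,g)$ and $(g,\zeta g)$ with $g\in G$; the points $(t_r,0)$ and $(0,t_{r'})$; and finitely many points $(mc,m'c')$, where $m,m'$ are Laurent monomials and $c,c'\in\Omega\cup\{1\}$.

\begin{itemize}
\item \emph{The curve $\Phi$.} It avoids the origin and the points $(g,g)$. By Lemma~\ref{le:torsion}, it avoids all $(g,\zeta g)$ if $\zeta$ lies outside a finite set. Every other point of $\sP$ is either $(c,c)$ with $c\in\Xi$, or its residue sweeps out a dense subset of the plane, of the diagonal, or of a horizontal or vertical line as the variables vary. None of these sets is contained in $\Phi$. This completes (1).

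\item \emph{Lines of type I--IV.} They contain the origin and no other point of the axes. The monomials in their slopes are
\[
1,\quad\zeta,\quad t_c,\quad\alpha_\rho/t_r,\quad\beta_\rho/t_{r'},\quad\alpha_\rho\beta_\rho/t_{r''},\quad\alpha_\rho,
\]
and they are pairwise different. For general values, the residue of a point $(x,y)$ off the axes can lie on such a line only if the monomial in $y/x$ is that of the line. For types II--IV, this singles out the points listed in the row of the line. For type I, it singles out the points $(\lambda,\lambda)$ and the points of $\Xi^2$, and different elements of $\Xi$ have different residues.

\item \emph{Lines of type V.} The Laurent polynomial $\bar c\,m/t_r+\bar c'm'/t_{r'}-1$ can be zero only if $m=t_r$ and $m'=t_{r'}$. In that case, the point is $(t_rr,t_{r'}r')$. The points on the axes cause no unwanted incidences, as the $t_r$ take different values. Finally, assume that the residue of $(g,\zeta^eg)$ lies on the line, where $e\in\{0,1\}$. Then $(g/t_r,\zeta^eg/t_{r'})$ is one of the finitely many points of $\mu^2$ on $x+y=1$, so $\zeta^et_r/t_{r'}$ lies in a fixed finite set. For general values, this forces $e=0$ and $r=r'$. But then $\bar r=1/2=g/t_r\in\mu$, contrary to the choice of $\ell$.
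\end{itemize}

It remains to prove (3). The line of type II gives $[\zeta g]=[\zeta][g]$ for all $g\in G$. Hence, $[\zeta]^{|G|}=1$, and so $[g]=g$ for all $g\in G$. Put $a_r:=[t_rr]/t_r$. The lines of type III give
\[
[c]=a_c\quad(c\in\Xi),\qquad[\alpha_\rho r]=\alpha_\rho a_r,\quad[\beta_\rho r']=\beta_\rho a_{r'},\quad[\alpha_\rho\beta_\rho r'']=\alpha_\rho\beta_\rho a_{r''}.
\]
The lines of type IV now yield $a_ra_{r'}=a_{r''}$, and those of type V yield $a_r+a_{r'}=1$. We conclude by Lemma~\ref{le:presentation}.
\end{proof}

\section{Construction of the Blow-Up}\label{sec:construction}

Let $\sZ\to S$ be as in Theorem~\ref{theo:main}, and let $Z$ be its base change to $O$. In this section, all schemes are defined over $O$, and a \emph{point} is a section over $O$. General choices are made over the separably closed residue field of $O$ and then lifted. Points of smooth schemes lift because $O$ is henselian, and sections of sufficiently positive twists lift by Serre vanishing. Cohomology groups and degrees always refer to the geometric special fibre.

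\subsection{The Curve and the Ruled Surface}

By Serre duality and Serre vanishing, we can choose a very ample line bundle $\sO(1)$ on $Z$ such that $H^1(Z,\sO(1))=0$ and
\[
H^i(Z,\Theta_Z(-j))=0\qquad\text{for all }i<n\text{ and }j\geq1.
\]
Let $V\subset Z$ be a smooth threefold cut out by $n-3$ general sections of $\sO(1)$, and let $B\subset V$ be a smooth curve cut out by two more. Choose disjoint points $p_1,\ldots,p_a$ of $B$, where $a\geq3$ and $a>\deg\sO_B(1)$. Since $N_{B/Z}=\sO_B(1)^{\oplus(n-1)}$, we have
\begin{equation}\label{eq:B}
H^0\bigl(B,N_{B/Z}(-p_1-\cdots-p_a)\bigr)=0.
\end{equation}

For $d\gg0$, let $C\subset V$ be cut out by two general sections $g_1,g_2$ of $\sO(d)$ that vanish at $p_1,\ldots,p_a$. The sections vanishing at these points embed their complement and have arbitrary differentials there. Hence, $C$ is smooth with geometrically connected fibres, the scheme $B\cap C$ is the union of the $p_i$, and the points
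\[
w_i:=\bigl(dg_1|_B(p_i):dg_2|_B(p_i)\bigr)\in\PP^1(O),\qquad i=1,\ldots,a,
\]
have pairwise distinct residues. The Koszul resolution of the ideal $I_C$ has $n-1$ terms, all of which are sums of negative twists of $\sO_Z$. It shows that
\begin{equation}\label{eq:C}
H^1(Z,\Theta_Z\otimes I_C)=0.
\end{equation}

\begin{notation}
Let $Z_1\to Z$ be the blow-up of $C$. Its exceptional divisor $E$ is the bundle of lines in $N_{C/Z}=\sO_C(d)^{\oplus2}\oplus\sO_C(1)^{\oplus(n-3)}$. The lines in $N_{C/V}=\sO_C(d)^{\oplus2}$ form a surface
\[
\Sigma=C\times\PP^1\subset E.
\]
\end{notation}

We have
\begin{equation}\label{eq:normal}
\sO_\Sigma(E)=\sO_C(d)\boxtimes\sO_{\PP^1}(-1),\qquad N_{\Sigma/E}=\bigl(\sO_C(1-d)\boxtimes\sO_{\PP^1}(1)\bigr)^{\oplus(n-3)}.
\end{equation}
The curve $B$ lifts to a curve $B_1\subset Z_1$. It meets $E$ transversally, precisely in the points $q_i:=(p_i,w_i)\in\Sigma$.

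\subsection{Two Functions on the Curve}

For $e\gg d$, two general pencils in $|\sO_C(e)|$ define separable morphisms $u,v\colon C\to\PP^1$ of the same degree
\begin{equation}\label{eq:degree}
b>\deg\sO_C(d).
\end{equation}
They have no common ramification point. Hence, $\varphi:=(u,v)\colon C\to\PP^1\times\PP^1$ is unramified, and $N_\varphi:=\varphi^*\Theta_{\PP^1\times\PP^1}/\Theta_C$ is a line bundle. Moreover, both $u$ and $v$ separate the $p_i$, and the fibres of $u$ through the $p_i$ are \'etale. These two properties persist if we add general points $p_{a+1},\ldots,p_{a'}$ of $C$. We do so until
\begin{equation}\label{eq:many}
a'>\deg N_\varphi.
\end{equation}
Put
\[
\Xi:=\{u(p_i),\,v(p_i)\mid1\leq i\leq a'\}\cup\{w_1,\ldots,w_a\}.
\]
We compose $u$ and $v$ with general automorphisms of $\PP^1$, and we make a general change of coordinates on the second factor of $\Sigma$. Then the following holds:
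\begin{itemize}
\item The listed elements of $\Xi$ belong to $O$, and their residues are pairwise distinct and different from $0$ and $1$.
\item For $c\in\Xi\cup\{0,1,\infty\}$, the map $u$ is \'etale over $c$, and $\varphi(C)$ is disjoint from $(c,c)$.
\item The part $\Phi\subset\mathbb A^2_k$ of the special fibre of $\varphi(C)$ meets both punctured axes.
\end{itemize}
We apply Proposition~\ref{prop:plane} to $\Xi$, the curve $\Phi$ and the set $\Delta$ of branch points of the special fibre of $u$. This gives $\Lambda$, $\sP$ and $\sL$. For each $x\in\Lambda\cup\{\infty\}$, the fibre $u^{-1}(x)$ consists of $b$ disjoint points.

\subsection{The Centres}

Let $\sD$ be the following set of smooth curves on $\Sigma$:
\begin{itemize}
\item the horizontal curves $H_\lambda:=C\times\{\lambda\}$ for $\lambda\in\Lambda\cup\{\infty\}$,
\item the fibres $F_p:=\{p\}\times\PP^1$ for all points $p$ with $u(p)\in\Lambda$,
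\item the graphs $\Gamma_L$ of the functions $L\circ u$ for $L\in\sL$, and the graph $\Gamma_v$ of $v$.
\end{itemize}
The graph belonging to the line $y=x$ is denoted by $\Gamma_u$. Let $\sQ$ be the following set of points of $\Sigma$:
\begin{itemize}
\item the points $(p,y)$ with $(u(p),y)\in\sP$,
\item the points $(p,\infty)$ with $u(p)=\infty$,
\item the points $(p_i,v(p_i))$ for $1\leq i\leq a'$, and $q_1,\ldots,q_a$.
\end{itemize}

\begin{lemma}\label{le:flat}
The points of $\sQ$ are pairwise disjoint. If a point $q\in\sQ$ meets a curve $D\in\sD$, then it is contained in $D$.
\end{lemma}

\begin{proof}
The elements of $\Lambda$ have distinct residues. This proves the first statement, and the second one for $H_\lambda$ and $F_p$. The points $(p,\infty)$ lie on every $\Gamma_L$. For all other points $(p,y)\in\sQ$, we have $(u(p),y)\in\sP\cup\Xi^2$, so Proposition~\ref{prop:plane}(2) settles the case $D=\Gamma_L$. Finally, $\Gamma_v$ contains the points $(p_i,v(p_i))$. It misses all the others because $\varphi(C)$ avoids $\sP$ and $(\infty,\infty)$, and because $v(p_i)$ and $w_i$ have different residues.
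\end{proof}

\begin{definition}\label{def:X}
We obtain $\sX$ from $Z_1$ by blowing up, in this order:
\begin{enumerate}
\item the points of $\sQ$,
\item the strict transform of $B_1$,
\item the strict transforms of the curves in $\sD$, one after the other,
\item the strict transform of $\Sigma$, provided that $n\geq4$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:smooth}
All these centres are smooth over $O$, and their formation commutes with base change. Indeed, the first step replaces $\Sigma$ by its blow-up $\Sigma'$ in $\sQ$. By Lemma~\ref{le:flat}, each $D\in\sD$ lifts isomorphically to a divisor $D'\subset\Sigma'$. The first step also separates $B_1$ from $\Sigma$. In the third step, we only blow up Cartier divisors of $\Sigma'$. Thus, the strict transform of $\Sigma'$ is again $\Sigma'$ at each stage, and the remaining curves $D'$ are unchanged, regardless of how they intersect.

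Since only finitely many data are involved, $\sX$ is defined over an \'etale neighbourhood of $s$.
\end{remark}

\section{Deformations of the Blow-Up}\label{sec:deformations}

From now on, the symbols $Z,C,\Sigma,\ldots$ stand for the special fibres over $k$, and $X$ is the special fibre of $\sX$. Let $X_A$ be an arbitrary deformation of $X$ over an Artin ring $A$.

\subsection{Recovering the Configuration}

Applying Lemma~\ref{le:blowup} repeatedly, we obtain canonical deformations of all intermediate blow-ups and of all centres. In particular, we get a pair $C_A\subset Z_A$, its blow-up $Z_{1,A}$ with exceptional divisor $E_A$, and a section $q_A$ of $Z_{1,A}$ for each $q\in\sQ$.

For $D\in\sD\cup\{B_1\}$, the corresponding deformed centre maps isomorphically onto a curve $D_A\subset Z_{1,A}$ by Remark~\ref{rem:basic}. If $q\in\sQ$ lies on $D$, then the strict transform of $D$ meets the exceptional divisor over $q$ transversally. This intersection point deforms to a section. Hence,
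\begin{equation}\label{eq:incidence}
q\in D\quad\Longrightarrow\quad q_A\subset D_A.
\end{equation}

\begin{lemma}\label{le:surface}
There is a canonical deformation $\Sigma_A\subset E_A$ of $\Sigma$ that contains $D_A$ for all $D\in\sD$, and hence all sections $q_A$.
\end{lemma}

\begin{proof}
\underline{The case $n=3$:} Here $\Sigma=E$, and we take $\Sigma_A:=E_A$. We have to show that the canonical section of $\sO(E_A)$ vanishes on $D_A$. By \eqref{eq:normal} and \eqref{eq:degree}, the bundle $\sO(E)$ has degree $-1$ on the fibres $F_p$ and degree $\deg\sO_C(d)-b<0$ on the graphs. Thus, Remark~\ref{rem:basic} applies to these curves.

A horizontal curve $H_\lambda$ contains the $b$ points $(p,\lambda)\in\sQ$ with $u(p)=\lambda$. They lie on $\Gamma_u$, so their deformations lie in $E_A$ by \eqref{eq:incidence}. The canonical section therefore vanishes along $b$ disjoint sections of $H_{\lambda,A}$. Since $E\cdot H_\lambda=\deg\sO_C(d)<b$, it is zero on $H_{\lambda,A}$.

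\underline{The case $n\geq4$:} The last centre gives a deformation $\Sigma'_A$ of $\Sigma'$. It embeds into the deformations of all blow-ups from step (1) of Definition~\ref{def:X} onwards. The exceptional divisor over $D'$ cuts out on $\Sigma'$ the reduced curve $D'$. Its deformation therefore cuts out on $\Sigma'_A$ a flat curve, which maps isomorphically to the deformed centre. Thus, this centre lies in $\Sigma'_A$.

By Lemma~\ref{le:blowup}, the surface $\Sigma'_A$ contracts to a deformation $\Sigma_A$ of $\Sigma$, whose structure sheaf is the direct image of $\sO_{\Sigma'_A}$. So the map $\Sigma'_A\to Z_{1,A}$ factors through a closed immersion of $\Sigma_A$, and the image contains all curves $D_A$. It lies in $E_A$ because $H^0(\sO_\Sigma(E))=0$ by \eqref{eq:normal}.
\end{proof}

The projection $\Sigma_A\to C_A$ is smooth with fibres $\PP^1$. The deformations of the horizontal curves and of the graphs are sections of it. There is a unique isomorphism
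\begin{equation}\label{eq:triv}
\Sigma_A\simeq C_A\times\PP^1
\end{equation}
over $C_A$ that takes the deformations of $H_0$, $H_1$ and $H_\infty$ to the constant sections $0$, $1$ and $\infty$. In these coordinates, we have:
\begin{itemize}
\item For $\lambda\in\Lambda$, the curve $H_{\lambda,A}$ avoids the section $\infty$. So it is the graph of a global function $[\lambda]\in A$ with residue $\bar\lambda$. By construction, $[0]=0$ and $[1]=1$.
\item The curve $F_{p,A}$ maps to an affine neighbourhood of $p$ and has only constant global functions. So it is the fibre over a section $p_A$ of $C_A$.
\item The deformations of $\Gamma_L$, $\Gamma_u$ and $\Gamma_v$ are the graphs of morphisms $f_L$, $u_A$ and $v_A$ from $C_A$ to $\PP^1_A$.
\end{itemize}
The incidences \eqref{eq:incidence} translate into the following equations, where $p$ runs through the points of the original fibre $u^{-1}(x)$:
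\begin{align}
u_A(p_A)&=[x]&&\text{for }x\in\Lambda,\label{eq:u}\\
f_L(p_A)&=[y]&&\text{for }(x,y)\in\sP\text{ on }L,\label{eq:f}\\
v_A(p_{i,A})&=[v(p_i)]&&\text{for }1\leq i\leq a'.\label{eq:v}
\end{align}
In the last equation, $v(p_i)$ denotes the element of $\Xi\subset\Lambda$ from Section~\ref{sec:construction}.

\begin{prop}\label{prop:coordinates}
For each $L\in\sL$, there is an affine function $L_A$ over $A$ with $f_L=L_A\circ u_A$. The map $\lambda\mapsto[\lambda]$ is induced by a unique homomorphism $R\to A$.
\end{prop}

\begin{proof}
The polar divisors of $f_L$ and $u_A$ are \'etale of degree $b$ over $A$. Both graphs contain the deformations of the $b$ points $(p,\infty)\in\sQ$, which lie on the section $\infty$. Hence, the polar divisors coincide.

Choose a point $(x,y)\in\sP$ on $L$. By \eqref{eq:u} and \eqref{eq:f}, the functions $u_A-[x]$ and $f_L-[y]$ vanish along the same $b$ disjoint sections, so their zero divisors coincide as well. Their quotient is a global unit on $C_A$, that is, an element of $A^*$. This proves the first statement.

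Evaluating at the sections $p_A$ gives $[y]=L_A([x])$ for all $(x,y)\in\sP$ on $L$. The second statement now follows from Proposition~\ref{prop:plane}(3).
\end{proof}

All constructions above are canonical and compatible with base change. Thus, Proposition~\ref{prop:coordinates} defines a morphism of functors
\[
\gamma\colon\Def_X\longrightarrow h_R.
\]

\subsection{First Order Deformations}

\begin{prop}\label{prop:tangent}
The morphism $\gamma$ is injective on tangent spaces.
\end{prop}

\begin{proof}
Let $A=k[\eps]/(\eps^2)$, and assume that $[\lambda]=\bar\lambda$ for all $\lambda\in\Lambda$. We show that $X_A$ is trivial by going through the centres.

\emph{The curve $C$.} The morphism $(u_A,v_A)\colon C_A\to\PP^1\times\PP^1$ is a first order deformation of $\varphi$ with fixed target. Such deformations are classified by $H^0(C,N_\varphi)$ (cf. \cite[Section~3.4]{Ser06}). By \eqref{eq:u} and \eqref{eq:v}, each section $p_{i,A}$ is mapped to a constant point. The class of the deformation therefore vanishes at $p_1,\ldots,p_{a'}$, and it is zero by \eqref{eq:many}. Hence, we can identify $C_A$ with $C\times\Spec A$ in such a way that $u_A=u$ and $v_A=v$.

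\emph{The configuration on $\Sigma$.} The sections $p_A$ are constant by \eqref{eq:u}, since $u$ is \'etale at $p$. Each $L_A$ is the constant deformation of $L$, as it takes constant values at two distinct constant arguments. Thus, all curves $D_A$ with $D\in\sD$ are constant with respect to \eqref{eq:triv}. The same holds for the sections $q_A$, because every $q\in\sQ$ is a transversal intersection point of a horizontal curve with a fibre $F_p$ or with $\Gamma_u$.

\emph{The variety $Z$.} First order deformations of $Z$ together with an embedding of $C\times\Spec A$ are classified by $H^1(Z,\Theta_Z\otimes I_C)$. By \eqref{eq:C}, the trivialization of $C_A$ extends to a trivialization of $Z_A$. It induces trivializations of $Z_{1,A}$ and $E_A$.

\emph{The curve $B$.} The image of $B_{1,A}$ in $Z_A$ is a deformation of $B$, given by a section of $N_{B/Z}$. For $1\leq i\leq a$, it contains the image of $q_{i,A}$, which is the constant section $p_{i,A}$. By \eqref{eq:B}, this deformation is constant. The section of $N_{B_1/Z_1}$ that describes $B_{1,A}$ then vanishes outside $E$, hence everywhere. In particular, the sections $q_{i,A}\subset B_{1,A}\cap E_A$ are constant in $Z_{1,A}$.

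\emph{The embedding of $\Sigma$.} With respect to the trivializations of both sides, the embedding $\Sigma_A\subset E_A$ is a morphism over $C_A$. It is therefore given by a section $\xi$ of $\Theta_{E/C}|_\Sigma$. Since $d>1$, formula \eqref{eq:normal} shows that $H^0(\Sigma,N_{\Sigma/E})=0$, and so
\[
\xi\in H^0(\Sigma,\Theta_{\Sigma/C})=H^0(\PP^1,\Theta_{\PP^1}).
\]
The sections $q_{i,A}$ are constant both in $\Sigma_A$ and in $E_A$. Thus, $\xi$ vanishes at the three distinct points $\bar w_1,\bar w_2,\bar w_3$, which implies $\xi=0$.

We conclude that $\Sigma_A$, the curves $D_A$ and the sections $q_A$ are all constant in $Z_{1,A}$. Hence, the first blow-up in Definition~\ref{def:X} is deformed trivially. Suppose that this holds for all blow-ups preceding a given centre. The deformation of this centre is then described by a section of its normal bundle. This section vanishes on the dense open subset over which the map to $Z_1$ is an isomorphism, so it is zero. By induction, $X_A$ is trivial.
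\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

We can now compare the family $\sX$ with a hull of $\Def_X$.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $\sX$ be the family of Definition~\ref{def:X}. By Remark~\ref{rem:smooth}, it is obtained from $\sZ$ by blow-ups with smooth centres over an \'etale neighbourhood of $s$. It defines a morphism $\iota\colon h_R\to\Def_X$.

If $X_A$ is the pull-back of $\sX$ along $\psi\colon R\to A$, then its centres are the pull-backs of the centres of $\sX$, by the uniqueness in Lemma~\ref{le:blowup}. Hence, $[\lambda]=\psi(\lambda)$ for all $\lambda\in\Lambda$, which means that $\gamma\circ\iota=\id$.

Let $\eta\colon h_P\to\Def_X$ be a hull. Since $\eta$ is smooth, $\iota$ lifts to a morphism $h_R\to h_P$, given by a homomorphism $\sigma\colon P\to R$. The morphism $\gamma\circ\eta$ is given by a homomorphism $\tau\colon R\to P$, and $\sigma\circ\tau=\id$. In particular, $\tau$ is injective. By Proposition~\ref{prop:tangent}, it is surjective on cotangent spaces relative to $W$, hence surjective. Thus, $\tau$ and $\sigma$ are isomorphisms, and $\iota$ is a hull. Being surjective and having a left inverse, $\iota$ is an isomorphism.
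\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:complex}]
(1) The data $Z$, $S$ and $s$ are defined over a number field $K$. Spread out the family $Z\times S\to S$ over a ring $\sO_K[1/N]$, and regard the base as a scheme of finite type over $\ZZ$. Since $\sO_K\otimes\CC$ is a product of copies of $\CC$, the ring $R$ at the given complex point is the completed local ring of the complex germ $(S,s)$. Let $\sX$ be given by Theorem~\ref{theo:main}. Its special fibre $X$ is an iterated blow-up of $Z$. The classifying map from $(S,s)$ to the Kuranishi space of $X$ induces an isomorphism of completed local rings, so it is an isomorphism of analytic germs.

(2) The condition is sufficient by (1). Conversely, let $X$ be a projective manifold with Kuranishi space $\Spec A$. It is the fibre over a complex point of a smooth projective family over a $\QQb$-variety $T$. Near this point, the classifying map from the reduced space $T(\CC)$ to $\Spec A$ is constant. So all nearby fibres are isomorphic to $X$, and some of them lie over points of $T(\QQb)$. Thus, $X$ is defined over $\QQb$. The same is true for $A$, since the formation of the hull commutes with extension of the ground field.

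(3) Take for $Z$ the projective space if $\kappa=-\infty$, a smooth hypersurface of degree $n+2$ in $\PP^{n+1}$ if $\kappa=0$, and a general hypersurface of bidegree $(\kappa+2,n+2-\kappa)$ in $\PP^\kappa\times\PP^{n+1-\kappa}$ if $\kappa\geq1$, all defined over $\QQb$. In the last case, the canonical bundle is $\sO_Z(1,0)$. Each $Z$ is simply connected of Kodaira dimension $\kappa$, and blowing up preserves both properties. By (1), some blow-up $X$ of $Z$ has Kuranishi space $\Spec\CC[t]/(t^2)$. This space has only one point, so $X$ is rigid, whereas $h^1(X,\Theta_X)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:charp}]
(1) The variety $Z$ is a geometric fibre of a smooth projective family over a scheme $S$ of finite type over $\FF_p$. Theorem~\ref{theo:main} gives a blow-up $X$ whose universal deformation ring is annihilated by $p$. Every local Artin ring with residue field $k$ is canonically a $W(k)$-algebra, so the claim follows.

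(2) The lift descends to $W_m(\FF_q)$ for some power $q$ of $p$. We apply Theorem~\ref{theo:main} with $S=\Spec W_m(\FF_q)$, for which $R=W_m(k)$.
\end{proof}

\begin{thebibliography}{Mum62}

\bibitem[AZ17]{AZ17} P.~Achinger and M.~Zdanowicz, \emph{Some elementary examples of non-liftable varieties}, Proc. Amer. Math. Soc. \textbf{145} (2017).

\bibitem[BC18]{BC18} I.~Bauer and F.~Catanese, \emph{On rigid compact complex surfaces and manifolds}, Adv. Math. \textbf{333} (2018).

\bibitem[BG20]{BG20} I.~Bauer and C.~Gleissner, \emph{Fermat's cubic, Klein's quartic and rigid complex manifolds of Kodaira dimension one}, Doc. Math. \textbf{25} (2020).

\bibitem[BP21]{BP21} I.~Bauer and R.~Pignatelli, \emph{Rigid but not infinitesimally rigid compact complex manifolds}, Duke Math. J. \textbf{170} (2021).

\bibitem[BBP22]{BBP22} C.~B\"ohning, H.-C.~Graf von Bothmer and R.~Pignatelli, \emph{A rigid, not infinitesimally rigid surface with $K$ ample}, Boll. Unione Mat. Ital. \textbf{15} (2022).

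\bibitem[Box92]{Box92} J.~Boxall, \emph{Autour d'un probl\`eme de Coleman}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992).

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[Hor76]{Hor76} E.~Horikawa, \emph{On deformations of holomorphic maps III}, Math. Ann. \textbf{222} (1976).

\bibitem[KM98]{KM98} M.~Kapovich and J.~Millson, \emph{On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties}, Publ. Math. IH\'ES \textbf{88} (1998).

\bibitem[Kod63]{Kod63} K.~Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. \textbf{85} (1963).

\bibitem[LS14]{LS14} C.~Liedtke and M.~Satriano, \emph{On the birational nature of lifting}, Adv. Math. \textbf{254} (2014).

\bibitem[Mn\"e88]{Mne88} N.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, in: Topology and Geometry -- Rohlin Seminar, Lecture Notes in Math. \textbf{1346}, Springer, 1988.

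\bibitem[MK71]{MK71} J.~Morrow and K.~Kodaira, \emph{Complex Manifolds}, Holt, Rinehart and Winston, 1971.

\bibitem[Mum62]{Mum62} D.~Mumford, \emph{Further pathologies in algebraic geometry}, Amer. J. Math. \textbf{84} (1962).

\bibitem[Par02]{Par02} K.~Paranjape, \emph{A geometric characterization of arithmetic varieties}, Proc. Indian Acad. Sci. Math. Sci. \textbf{112} (2002).

\bibitem[Sch68]{Sch68} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. \textbf{130} (1968).

\bibitem[Ser06]{Ser06} E.~Sernesi, \emph{Deformations of Algebraic Schemes}, Grundlehren Math. Wiss. \textbf{334}, Springer, 2006.

\bibitem[Vak06]{Vak06} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006).

\end{thebibliography}

\end{document}
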